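# On the Brauer group of monoidal ∞-categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brauer group of $k$-linear presentably monoidal stable ∞-categories contains a free abelian group of infinite rank for every algebraically closed field $k$ of characteristic zero. The generators are derived categories of fourth powers of elliptic curves with complex multiplication, equipped with a twisted convolution product. Over each of these bases of enrichment, presentably bitensored ∞-categories are equivalent to $k$-linear ∞-categories, although the base is not Morita trivial. In particular, the étale local triviality of derived Azumaya algebras fails one categorical level higher, already over $\mathbb C$. The proof lifts t-structures from a supersingular reduction and ends with Bogomolov's inequality.

**Contents**

1. Introduction
2. Azumaya monoidal ∞-categories
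3. t-structures via reduction
4. Convolution on cohomology
5. Non-trivial Brauer classes

## 1. Introduction

Gepner–Haugseng [GH] and Hinich [Hi] develop ∞-categories enriched in a monoidal ∞-category $\mathcal V$ that need not be symmetric. Heine [He] studies enrichment in two presentable bases $\mathcal V,\mathcal W$ at once. He identifies it with enrichment in $\mathcal V\otimes\mathcal W^{\rm rev}$, uses it to enrich ∞-categories of enriched functors, and shows that bienriched ∞-categories freely generate presentably bitensored ones [He, Theorems 1.1, 1.2, 1.5]. Bitensored ∞-categories thus serve to pass from one base to another. Two bases are Morita equivalent if an invertible bitensored ∞-category connects them, and then they carry the same theory of presentable enriched ∞-categories.

One may ask how much of a base its bitensored ∞-categories remember. Let $k$ be a field and let $\mathcal V$ be $k$-linear. In the extreme case, presentably $\mathcal V,\mathcal V$-bitensored $k$-linear ∞-categories are the same as $k$-linear ∞-categories. Such a base is Azumaya, that is, invertible up to Morita equivalence. The Morita classes of Azumaya bases form a group $\mathrm{Br}_2(k)$, whose zero is represented by the ∞-categories of endofunctors $\mathrm{End}_k(\mathcal C)$ of non-zero dualizable $\mathcal C$.

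Earlier results suggest that this group vanishes when $k$ is algebraically closed. One categorical level lower, Toën [To] proves that derived Azumaya algebras over a commutative ring $R$ are étale locally trivial and are classified by $H^1_{\text{ét}}(R,\mathbb Z)\times H^2_{\text{ét}}(R,\mathbb G_m)$. Antieau–Gepner [AG] extend this to connective ring spectra, and Stefanich [St] shows that over an ordinary ring every invertible presentable stable ∞-category comes from such an algebra. Haugseng [Ha, §1.2] asks whether the pattern continues for $\mathbb E_n$-algebras, with answer $H^n_{\text{ét}}(R,\mathbb Z)\times H^{n+1}_{\text{ét}}(R,\mathbb G_m)$. Sanford–Snyder [SS] confirm the analogous prediction $H^3(k,\mathbb G_m)$ for multi-fusion categories. We prove that for monoidal stable ∞-categories the prediction is false.

**Theorem 1.1** (Theorem 5.6). *For every algebraically closed field $k$ of characteristic zero, $\mathrm{Br}_2(k)$ contains a free abelian group of infinite rank.*

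The examples are explicit. Let $p\equiv3\pmod4$ be a prime and $E_p$ an elliptic curve with complex multiplication by $\mathbb Z[\frac{1+\sqrt{-p}}2]$. We equip the derived ∞-category of $E_p^4$ with the product
$$F*G=\mathrm{add}_*\big((F\boxtimes G)\otimes P\big)$$
for a suitable line bundle $P$ on $E_p^4\times E_p^4$, and call the result $\mathcal W_p$.

**Theorem 1.2** (Lemma 2.10, Theorem 5.6). *The monoidal ∞-categories $\mathcal W_p$ are Azumaya, and their classes are linearly independent in $\mathrm{Br}_2(k)$.*

The $\mathcal W_p$ are smooth and proper and have trivial Drinfeld center. So the theorem of Etingof–Nikshych–Ostrik that the center determines a complex fusion category up to Morita equivalence [ENO, Theorem 3.1] has no derived analogue. The classes are also not locally trivial, and they are not rigid under specialization:

**Corollary 1.3** (Corollary 5.7). *The classes $[\mathcal W_p]$ remain linearly independent over every non-zero commutative $k$-algebra. There are complete discrete valuation rings $R$ with algebraically closed residue field $\kappa$ for which $\mathrm{Br}_2(R)\to\mathrm{Br}_2(\kappa)$ is not injective.*

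In terms of enriched functors we obtain the following.

**Corollary 1.4** (Corollary 5.8). *Presentably $\mathcal W_p,\mathcal W_p$-bitensored $k$-linear ∞-categories are equivalent to $k$-linear ∞-categories. But there is no small $\mathcal W_p$-enriched ∞-category $\mathcal C$ for which the ∞-category of enriched functors from $\mathcal C$ to its enriched presheaves is $\mathrm D(k)$.*

The proof compares $\mathcal W_p$ with a Galois conjugate $\mathcal W'_p$ that has the same reduction modulo $p$. The base $\mathcal V=(\mathcal W_p\otimes\mathcal W_p'^{\,\rm rev})^{\otimes n}$ therefore reduces to the endofunctors of the derived ∞-category of a supersingular abelian variety $B$. We lift t-structures from this reduction to characteristic zero. If $\mathcal V\simeq\mathrm{End}_k(\mathcal C)$, the lifted t-structures extract from the endofunctors of rank one a perfect complex of rank one in a heart. This step does not require $\mathcal C$ to have any compact objects. Hodge theory then determines the Hilbert polynomial of an associated complex on $B$, and that polynomial violates Bogomolov's inequality.

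Twisted convolution linearizes Polishchuk's Heisenberg groupoid [P1, P2]. Polishchuk constructs representations of this groupoid from Lagrangian subvarieties; our problem is to exclude all invertible representations. Similar convolution categories on real tori appear in Chern–Simons theory [FHLT]. The lattice $H_1(E_p^4,\mathbb Z)$ carries the form $E_8$, and our examples were suggested by the principle that a gravitational anomaly forbids boundary conditions [HOW]. The last step resembles Voisin's use of positivity on Weil tori [Vo].

We do not compute the whole group $\mathrm{Br}_2(k)$, and we do not treat fields of positive characteristic. Since $\mathcal W_p$ is not generated by its unit, our result concerns the many-object form of Haugseng's question and not $\mathbb E_2$-algebras.

### 1.1. Notation and terminology

We use the language of [HA]. Functors between derived ∞-categories are derived, and t-structures are indexed cohomologically. For a commutative ring $R$ we write

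- $\mathrm D(R)$ for its derived ∞-category,
- $\mathrm{Pr}_R$ for the ∞-category of $\mathrm D(R)$-modules in presentable ∞-categories, with tensor product $\otimes$ and internal hom $\mathrm{Fun}_R$,
- $\mathrm{End}_R(\mathcal M)=\mathrm{Fun}_R(\mathcal M,\mathcal M)$ and $\mathcal M^\vee=\mathrm{Fun}_R(\mathcal M,\mathrm D(R))$,
- $\mathcal V^{\rm rev}$ for the reverse of a monoidal ∞-category $\mathcal V$,
- $\mathrm D(X)\supset\mathrm{Perf}(X)$ for the quasi-coherent and the perfect complexes on a scheme $X$.

For smooth projective $R$-schemes $X,Y$ there are equivalences [BFN]
$$\mathrm D(X)\otimes\mathrm D(Y)\simeq\mathrm D(X\times Y)\simeq\mathrm{Fun}_R(\mathrm D(Y),\mathrm D(X)).$$
The second sends $K$ to the functor $G\mapsto K(G):=\mathrm{pr}_{1*}(K\otimes\mathrm{pr}_2^*G)$. In particular, $\mathrm D(X)$ is self-dual. We write kernels with variables, and $\int_x$ for pushforward along the variable $x$.

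A *noetherian heart* $\mathcal A\subset\mathrm{Perf}(X)$ is the heart of a bounded t-structure all of whose objects are noetherian. Such a t-structure extends to $\mathrm D(X)=\mathrm{Ind}(\mathrm{Perf}(X))$. The extension has heart $\mathrm{Ind}(\mathcal A)$, and its cohomology functors $\mathcal H^n$ preserve filtered colimits [AGH, Proposition 2.13]. Since $\mathcal A$ is noetherian, it is closed under subobjects and quotients in $\mathrm{Ind}(\mathcal A)$.

## 2. Azumaya monoidal ∞-categories

In this section we define the Brauer group and construct the examples.

### 2.1. The Brauer group

**Definition 2.1.** Let $R$ be a commutative ring.

1. An *$R$-linear monoidal ∞-category* is an associative algebra in $\mathrm{Pr}_R$.
2. Two such algebras $\mathcal V,\mathcal W$ are *Morita equivalent* if there is a $\mathcal V,\mathcal W$-bimodule in $\mathrm{Pr}_R$ that is invertible for the relative tensor product. We call $\mathcal V$ *Morita trivial* if it is Morita equivalent to $\mathrm D(R)$.
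3. We call $\mathcal V$ *Azumaya* if $\mathcal V\otimes\mathcal W$ is Morita trivial for some $\mathcal W$.

The Morita classes of Azumaya algebras form an abelian group $\mathrm{Br}_2(R)$ under $\otimes$. It is a priori large, and it is functorial in $R$.

**Lemma 2.2.**

1. *If $\mathcal M\in\mathrm{Pr}_R$ is dualizable and has $\mathrm D(R)$ as a retract, then $\mathcal M$ is an invertible $\mathrm{End}_R(\mathcal M),\mathrm D(R)$-bimodule.*
2. *Every Morita trivial $\mathcal V$ is monoidally equivalent to $\mathrm{End}_R(\mathcal C)$ for a dualizable $\mathcal C\in\mathrm{Pr}_R$.*

*Proof.* (1): We have $\mathcal M\otimes\mathcal M^\vee\simeq\mathrm{End}_R(\mathcal M)$. Hence the evaluation $\epsilon:\mathcal M^\vee\otimes_{\mathrm{End}_R(\mathcal M)}\mathcal M\to\mathrm D(R)$ becomes an equivalence after tensoring with $\mathcal M$. As $\epsilon$ is a retract of $\mathcal M\otimes\epsilon$, it is an equivalence.

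(2): Let $\mathcal C$ be an invertible $\mathcal V,\mathrm D(R)$-bimodule with inverse $\mathcal C'$. Then $(-)\otimes_{\mathcal V}\mathcal C$ is a $\mathrm{Pr}_R$-linear equivalence from right $\mathcal V$-modules to $\mathrm{Pr}_R$ that sends $\mathcal V$ to $\mathcal C$. It identifies $\mathcal V$ with $\mathrm{End}_R(\mathcal C)$, and $(-)\otimes\mathcal C'$ with $\mathrm{Fun}_R(\mathcal C,-)$. So $\mathcal C$ is dualizable. ∎

The following standard substitute for compact objects goes back to [SAG, §D.7].

**Lemma 2.3.** *Let $k$ be a field. Every dualizable $\mathcal C\in\mathrm{Pr}_k$ has a class of morphisms, which we call small, such that:*

1. *every object $x$ is a filtered colimit whose structure maps $x_\lambda\to x$ are small;*
2. *if $\mathcal C\otimes\mathcal C'$ is compactly generated and $f,f'$ are small morphisms of $\mathcal C,\mathcal C'$, then $f\boxtimes f'$ factors through a compact object.*

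*Proof.* Write $\mathcal C$ as a $k$-linear localization $r:\mathcal P\to\mathcal C$ of a compactly generated $\mathcal P$. Then $\mathcal C^\vee\otimes r:\mathrm{Fun}_k(\mathcal C,\mathcal P)\to\mathrm{End}_k(\mathcal C)$ is a localization, so $r$ has a section $j$ in $\mathrm{Pr}_k$. Call a morphism small if it has the form $r(g)$ for some $g:P\to j(x)$ with $P$ compact. Then (1) holds.

(2): Let $f=r(g)$ and $f'=r'(g')$ have targets $x$ and $x'$. Write $x\boxtimes x'$ as a filtered colimit of compact objects $X_\nu$. The source of $g\boxtimes g'$ is compact, so $g\boxtimes g'$ factors through some $(j\otimes j')(X_\nu)$. Now apply $r\otimes r'$. ∎

### 2.2. Twisted convolution

**Notation 2.4.** Let $E$ be an elliptic curve over a field or a discrete valuation ring $R$. Let $A=E^g$, with addition $\mathrm{add}:A\times A\to A$. The product polarization identifies $A$ with its dual; let $P$ be the Poincaré bundle on $A\times A$. For $\beta\in M_g(\mathrm{End}(E))$ put $P_\beta(x,y)=P(x,\beta y)$. This line bundle is additive in $x$, $y$ and $\beta$. Let $\beta^\dagger$ be the transposed matrix of dual isogenies. Then
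$$P_\beta(y,x)\simeq P_{\beta^\dagger}(x,y),\qquad P_\beta(ux,uy)\simeq P_{u^\dagger\beta u}(x,y).$$

**Construction 2.5.** The rule
$$(x,L)\cdot(y,M)=(x+y,\ L\otimes M\otimes P_\beta(x,y))$$
makes $\mathcal G=A\times B\mathbb G_m$ a group stack. The coherence conditions hold because an automorphism of a line bundle on a power of $A$ is determined by its value at the origin. This is the Heisenberg groupoid of [P1].

Pullback along the group law makes $\mathrm D(\mathcal G)$ a coalgebra in $\mathrm{Pr}_R$. It is the product of its $\mathbb G_m$-weight summands, each equivalent to $\mathrm D(A)$. The comultiplication maps the summand of weight one to its tensor square by $F\mapsto\mathrm{add}^*F\otimes P_\beta$. So this summand is a coalgebra. Its dual is an $R$-linear monoidal ∞-category $\mathcal V(\beta)$, with underlying ∞-category $\mathrm D(A)$ and product
$$F*G=\mathrm{add}_*\big((F\boxtimes G)\otimes P_\beta\big).$$
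The unit is the structure sheaf of the origin.

**Remark 2.6.** The construction commutes with base change. The evident homomorphisms of group stacks give monoidal equivalences
$$\mathcal V(\beta\oplus\beta')\simeq\mathcal V(\beta)\otimes\mathcal V(\beta'),\qquad\mathcal V(\beta)^{\rm rev}\simeq\mathcal V(\beta^\dagger),$$
and $u_*:\mathcal V(u^\dagger\beta u)\simeq\mathcal V(\beta)$ for every automorphism $u$ of $A$.

**Proposition 2.7.** *Suppose that $\varphi=\beta-\beta^\dagger$ is invertible, and let $\mathcal V=\mathcal V(\beta)$. The monoidal functor*
$$\mathcal V\otimes\mathcal V^{\rm rev}\to\mathrm{End}_R(\mathcal V),\qquad F\boxtimes G\mapsto F*(-)*G,$$
*is an equivalence. In particular, $\mathcal V$ is Azumaya with inverse $\mathcal V^{\rm rev}$.*

*Proof.* An object $M\in\mathrm D(A\times A)$ acts on $X\in\mathrm D(A)$ by pushing
$$M(x,y)\otimes X(v)\otimes P_\beta(x,v)\otimes P_\beta(x+v,y)$$
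forward along $(x,v,y)\mapsto x+v+y$. Put $w=x+y$. By additivity, the kernel of this functor at $(v+w,v)$ is
$$P_\beta(v,w)\otimes\int_x M(x,w-x)\otimes P_\beta(x,w-x)\otimes P_\varphi(x,v).$$
So the kernel arises from $M$ by automorphisms of $A\times A$, twists by line bundles, and the relative Fourier–Mukai transform with kernel $P_\varphi$. The latter is an equivalence because $\varphi$ is an automorphism [Mu, Theorem 1.1].

Pullback along the structure map and the zero section exhibit $\mathrm D(R)$ as a retract of $\mathrm D(A)$. So the last claim follows from Lemma 2.2 (1). ∎

### 2.3. Examples from complex multiplication

**Notation 2.8.** Let $p\equiv3\pmod4$ be a prime and $E_0$ the curve $y^2=x^3-x$ over $\overline{\mathbb F}_p$. It has $p+1$ points over $\mathbb F_p$, so its Frobenius $\pi$ satisfies $\pi^2=-p$. Its $2$-torsion is rational, so $\alpha=(1+\pi)/2$ is an endomorphism. The automorphism $\iota(x,y)=(-x,\sqrt{-1}\,y)$ anticommutes with $\pi$. Hence
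$$\iota^\dagger\alpha\iota=\iota^{-1}\alpha\iota=\bar\alpha.\tag{2.1}$$

By Deuring's lifting theorem [La, Chapter 13, Theorem 14], the pair $(E_0,\alpha)$ is the good reduction, at a place above $p$, of an elliptic curve $E_p$ with an endomorphism $\alpha$ over a number field. Then $\mathrm{End}(E_p)=\mathbb Z[\alpha]$ is the ring of integers of $\mathbb Q(\sqrt{-p})$.

**Definition 2.9.** Since $p-1\equiv2\pmod4$, it is a sum of three squares. Left multiplication by a pure integral quaternion of norm $p-1$ is an antisymmetric matrix $s\in M_4(\mathbb Z)$ with $s^2=-(p-1)$. Let $t$ be its upper triangular part, so that $t-t^{T}=s$. For the curve $E_p$ put
$$\mathcal W_p=\mathcal V(\alpha+t),\qquad\mathcal W_p'=\mathcal V(\bar\alpha+t).$$

**Lemma 2.10.**

1. *$\mathcal W_p$ and $\mathcal W'_p$ are Azumaya.*
2. *Over $\overline{\mathbb F}_p$, the functor $\iota_*$ is a monoidal equivalence from the reduction of $\mathcal W'_p$ to that of $\mathcal W_p$.*
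3. *Let $p_1,\dots,p_r\equiv3\pmod4$ be distinct primes. There is an automorphism of $\overline{\mathbb Q}$ whose base change carries $\mathcal W_{p_1}$ to $\mathcal W'_{p_1}$, and carries $\mathcal W_{p_i}$ to itself for $i>1$.*

*Proof.* (1): The matrices $\varphi$ of Proposition 2.7 are $\pm\pi+s$, and $(\pi+s)(\pi-s)=-p+(p-1)=-1$.

(2): This follows from (2.1) and Remark 2.6.

(3): We use the following facts of complex multiplication [Si, Chapter II, Theorems 2.2 and 4.3]. Let $j_p$ be the $j$-invariant of $E_p$. The curve has a model over $\mathbb Q(j_p)$. Its endomorphisms are defined over the Hilbert class field $L_p=\mathbb Q(\sqrt{-p},j_p)$, which is quadratic over $\mathbb Q(j_p)$. The non-trivial automorphism $c_p$ of this quadratic extension sends $\alpha$ to $\bar\alpha$.

The field $L_p$ is Galois over $\mathbb Q$ and unramified at all primes other than $p$. By Minkowski's theorem, $L_{p_1}\cap L_{p_2}\cdots L_{p_r}=\mathbb Q$. So some automorphism of $\overline{\mathbb Q}$ restricts to $c_{p_1}$ on $L_{p_1}$ and to the identity on the other $L_{p_i}$. ∎

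## 3. t-structures via reduction

In this section we lift t-structures from the special fiber of a smooth projective family to its geometric generic fiber. We then construct the t-structure that we will lift.

### 3.1. Lifting noetherian hearts

**Notation 3.1.** Let $R$ be a complete discrete valuation ring of characteristic zero, with uniformizer $\varpi$ and algebraically closed residue field $\kappa$. Let $k$ be an algebraic closure of its fraction field. We write $R'$ for the valuation ring of a varying finite subextension of $k$; its residue field is again $\kappa$. The subscripts $0$ and $k$ denote base change to $\kappa$ and to $k$.

**Theorem 3.2.** *Let $X$ be smooth and projective over $R$, and let $\mathcal A_0\subset\mathrm{Perf}(X_0)$ be a noetherian heart. The objects $\mathscr M_k$, for $\mathscr M\in\mathrm{Perf}(X_{R'})$ with $\mathscr M_0\in\mathcal A_0$, form a noetherian heart $\mathcal A\subset\mathrm{Perf}(X_k)$.*

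We call $\mathcal A$ the *lift* of $\mathcal A_0$, and $\mathscr M$ a *model* of $\mathscr M_k$.

*Proof.* Let $i:X_0\to X$ be the inclusion. The functor $i_*$ is conservative. The object $i_*i^*F$ is the cone of $\varpi:F\to F$, and there are fiber sequences $G[1]\to i^*i_*G\to G$.

*Step 1: a t-structure on $\mathrm D(X)$.* Put
$$\mathrm D(X)^{\le0}=\{F\mid i^*F\in\mathrm D(X_0)^{\le0}\}.$$
This subcategory is presentable and closed under colimits and extensions. So it defines a t-structure [HA, Proposition 1.4.4.11]. The functor $i_*$ is left t-exact by adjunction. By the fiber sequence above, it is right t-exact and fully faithful on hearts.

For $M$ in the heart write $M[\varpi]$ and $M/\varpi$ for the kernel and cokernel of $\varpi$. Then $i^*M$ is concentrated in degrees $-1,0$, and
$$i_*\mathcal H^{-1}(i^*M)=M[\varpi],\qquad i_*\mathcal H^0(i^*M)=M/\varpi.\tag{3.1}$$
So every object of the heart killed by $\varpi$ is in the image of $i_*$. Hence $i_*\mathcal A_0$ is closed under subobjects and quotients.

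Call $F$ *complete* if $\mathrm{RHom}(G[1/\varpi],F)=0$ for every perfect $G$. Equivalently, each $\mathrm{RHom}(G,F)$ is derived $\varpi$-complete. Perfect complexes are complete. Objects of the heart are complete too, since $G[1/\varpi]$ lies in $\mathrm D(X)^{\le n}$ for every $n$. By Nakayama's lemma, a complete $F$ with $i^*F=0$ is zero.

A complete $F$ with $i^*F$ perfect is perfect. Indeed, each $\mathrm{RHom}(G,F)$ is derived complete with perfect reduction, hence perfect over $R$. As $X$ is smooth, its diagonal lies in the thick subcategory generated by external products of perfect complexes. So $F$ lies in the thick subcategory generated by objects $\mathrm{RHom}(G,F)\otimes G'$ with $G,G'$ perfect.

*Step 2: restriction to perfect complexes.* Let $F$ be perfect, with $i^*F$ in degrees $[a,b]$. Then $F\in\mathrm D(X)^{\le b}$, and there are exact sequences
$$0\to\mathcal H^j(F)/\varpi\to i_*\mathcal H^j(i^*F)\to\mathcal H^{j+1}(F)[\varpi]\to0.$$
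By Step 1, $i^*\mathcal H^j(F)$ is perfect for all $j$ and vanishes for $j<a$. So $\mathcal H^j(F)$ is perfect for all $j$ and vanishes for $j<a$. Therefore $\tau^{<a}F$ is perfect and lies in $\mathrm D(X)^{\le n}$ for every $n$. Its reduction vanishes because the t-structure on $\mathrm{Perf}(X_0)$ is bounded. Hence $\tau^{<a}F=0$.

We obtain a bounded t-structure on $\mathrm{Perf}(X)$, whose heart we denote by $\mathcal A_R$. By the above and (3.1), a perfect complex $F$ has $i^*F\in\mathcal A_0$ if and only if $F\in\mathcal A_R$ and $F[\varpi]=0$. We call such objects *flat*.

*Step 3: torsion is bounded.* Let $M\in\mathcal A_R$ and $T_n=M[\varpi^n]$. We show that $M/T_N$ is flat for large $N$. The images of the $T_n$ in the noetherian object $M/\varpi$ are constant from some $N$ on. Since $T_n\cap\varpi M=\varpi T_{n+1}$, this gives
$$T_n=T_N+\varpi T_{n+1}\qquad(n\ge N).$$
After replacing $M$ by $M/T_N$, we have $T_n=\varpi T_{n+1}$ for all $n$. Let $T=\operatorname{colim}T_n$ in $\mathrm D(X)$. The maps $T_n/\varpi\to T_{n+1}/\varpi$ vanish, so $\mathcal H^0(i^*T)=0$. Thus $T\in\mathrm D(X)^{\le-1}$, and $T\to M$ is zero. The inclusion $T_1\to M$ factors through this map, so $T_1=0$.

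*Step 4: the generic fiber.* Steps 1–3 apply to every $R'$. Let $K'$ be its fraction field. The functor $\mathrm{Perf}(X_{R'})\to\mathrm{Perf}(X_{K'})$ is essentially surjective and inverts $\varpi$ on morphism groups. So it is t-exact for a unique bounded t-structure on the target. By Step 3, the heart consists of the generic fibers of flat objects. Enlarging $R'$ does not change the special fiber and so preserves flat objects. Passing to the filtered colimit, we get a bounded t-structure on $\mathrm{Perf}(X_k)$ with heart $\mathcal A$.

It remains to see that $\mathcal A$ is noetherian. Let $N_1\subset N_2\subset\cdots$ be subobjects of $\mathscr M_k$, with $\mathscr M$ a model. Choose an increasing sequence of rings $R_j$ such that $N_j\subset\mathscr M_k$ is defined over the fraction field of $R_j$. A multiple of the quotient map $\mathscr M_k\to\mathscr M_k/N_j$ extends to a map from $\mathscr M_{R_j}$ to a flat object. Let $\mathscr N_j$ be its kernel. Both $\mathscr N_j$ and $\mathscr M_{R_j}/\mathscr N_j$ are flat.

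Morphism groups into flat objects are torsion-free. So the base change of $\mathscr N_j$ to $R_{j+1}$ is contained in $\mathscr N_{j+1}$. The quotient is flat, being a subobject of the base change of $\mathscr M_{R_j}/\mathscr N_j$. Hence the $(\mathscr N_j)_0$ form an ascending chain in the noetherian object $\mathscr M_0$. This chain stabilizes, and by Nakayama's lemma so does the chain $N_j$. ∎

**Remark 3.3.** For complexes supported on the special fiber, such comparisons are due to Toda [Td] and Fushimi [Fu]. Deformation theorems for stability conditions are announced in the introduction of [LMPSZ]. Theorem 3.2 belongs to the same circle of ideas, and we have included the proof because we need the geometric generic fiber.

### 3.2. A Künneth formula

**Notation 3.4.** Let $\mathcal A\subset\mathrm{Perf}(Y)$ be a noetherian heart and $f$ a morphism of $\mathrm D(Y)$. Put
$$\mathrm{Im}_{\mathcal A}(f)=\bigoplus_n\mathrm{im}\,\mathcal H^n(f)\in\mathrm{Ind}(\mathcal A).$$
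If $f$ factors through a perfect complex, then $\mathrm{Im}_{\mathcal A}(f)$ is a subquotient of an object of $\mathcal A$, and so lies in $\mathcal A$.

**Lemma 3.5.** *Let $\mathcal A_i\subset\mathrm{Perf}(Y_i)$, $i=1,2,3$, be noetherian hearts. Let $\odot:\mathrm D(Y_1)\times\mathrm D(Y_2)\to\mathrm D(Y_3)$ preserve colimits in each variable and send $\mathcal A_1\times\mathcal A_2$ to $\mathcal A_3$. Then for all morphisms $f,g$,*
$$\mathrm{Im}_{\mathcal A_3}(f\odot g)\simeq\mathrm{Im}_{\mathcal A_1}(f)\odot\mathrm{Im}_{\mathcal A_2}(g).$$

*Proof.* Let $F,G$ be perfect. The maps $\tau^{\le a}F\odot\tau^{\le b}G\to F\odot G$ induce a natural map
$$\bigoplus_{a+b=n}\mathcal H^a(F)\odot\mathcal H^b(G)\to\mathcal H^n(F\odot G).$$
If $F$ lies in the heart, this map is an isomorphism, since $F\odot(-)$ is t-exact.

In general let $a$ be the top degree of $F$. By naturality, $F\odot G\to\tau^{\ge a}F\odot G$ is surjective on cohomology. So the long exact sequence for $\tau^{<a}F\to F\to\tau^{\ge a}F$ breaks into short exact sequences, and the map is an isomorphism by induction on the amplitude of $F$. Passing to filtered colimits, we obtain a natural isomorphism for all $F,G$. Finally, $\odot$ is exact on the hearts in each variable, so it preserves images. ∎

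### 3.3. A heart on an abelian variety

The next heart is the usual tilt of coherent sheaves [Br, BMT].

**Proposition 3.6.** *Let $B$ be an abelian variety of even dimension $m\ge2$ over an algebraically closed field. Let $b,\omega\in\mathrm{NS}(B)_{\mathbb Q}$ with $\omega$ ample, and put*
$$\mathrm{ch}^b=e^{-b}\,\mathrm{ch},\qquad h_G(z)=\int_B\mathrm{ch}^b(G)\,e^{z\omega}.$$
*There is a noetherian heart $\mathcal T\subset\mathrm{Perf}(B)$ with the following property: if $G\in\mathcal T$ and $h_G=\lambda(z^2+c)^{m/2}$ for some $\lambda\in\mathbb Q$ and $c>0$, then $G=0$.*

*Proof.* In this proof $\mathcal H^j$ denotes cohomology sheaves. Put $v_j=\int\mathrm{ch}^b_j\,\omega^{m-j}$, so that $h_G=\sum_jv_j(G)\,z^{m-j}/(m-j)!$. Use the slope $v_1/v_0$, which is $+\infty$ on torsion sheaves. Let $\mathcal T$ consist of the complexes $G$ in degrees $-1,0$ such that all Harder–Narasimhan slopes of $\mathcal H^{-1}(G)$ are $\le0$ and all those of $\mathcal H^0(G)$ are $>0$.

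This is a tilt of $\mathrm{Coh}(B)$ at a torsion pair, hence the heart of a bounded t-structure. The function $v_1$ is non-negative and discrete on $\mathcal T$. If $v_1(G)=0$, then $\mathcal H^{-1}(G)$ is zero or semistable of slope $0$, and $\mathcal H^0(G)$ is supported in codimension at least $2$.

We check that $\mathcal T$ is noetherian. Let $N_j\subset M$ be an ascending chain and $M_j=M/N_j$. After dividing by a late term of the chain, we may assume that $v_1(N_j)=0$ and that $\mathcal H^0(M)\to\mathcal H^0(M_j)$ is an isomorphism for all $j$. We get exact sequences
$$0\to\mathcal H^{-1}(N_j)\to\mathcal H^{-1}(M)\to\mathcal H^{-1}(M_j)\to\mathcal H^0(N_j)\to0.$$
The subsheaves $\mathcal H^{-1}(N_j)$ stabilize; let $Q$ be the quotient of $\mathcal H^{-1}(M)$ by their union. For large $j$ the torsion-free sheaves $\mathcal H^{-1}(M_j)$ then form an ascending chain in $Q^{\vee\vee}$, which also stabilizes. So the $M_j$ stabilize.

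Let $F$ be a torsion-free semistable sheaf of slope $0$. Bogomolov's inequality
$$\int\big((\mathrm{ch}^b_1)^2-2\,\mathrm{ch}^b_0\,\mathrm{ch}^b_2\big)(F)\,\omega^{m-2}\ge0$$
holds on $B$ in every characteristic. Indeed, in positive characteristic $F$ is strongly semistable because $\Omega_B$ is trivial [MR, Theorem 2.1], and the inequality holds for strongly semistable sheaves [Lg, Theorem 3.2]. With the Hodge index theorem it gives $v_2(F)\le0$. Hence every $G\in\mathcal T$ with $v_1(G)=0$ satisfies
$$v_0(G)\le0\le v_2(G).$$

Now let $h_G=\lambda(z^2+c)^{m/2}$. Then $v_1(G)=0$, and both $v_0(G)$ and $v_2(G)$ are positive multiples of $\lambda$. So $\lambda=0$. Then $\mathcal H^{-1}(G)$ has rank zero and vanishes. Thus $G$ is a sheaf with $h_G=0$. The polynomial of a non-zero sheaf has positive leading coefficient, so $G=0$. ∎

We will use the constant families of t-structures of Abramovich–Polishchuk.

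**Theorem 3.7** ([AP, Theorem 2.6.1], [P3, Theorem 3.3.6]). *Let $B,S$ be smooth projective varieties over an algebraically closed field, $\mathcal L$ an ample line bundle on $S$, and $\mathcal T\subset\mathrm{Perf}(B)$ a noetherian heart. Then*
$$\mathcal T_S=\{K\in\mathrm{Perf}(B\times S)\mid K(\mathcal L^r)\in\mathcal T\text{ for all }r\gg0\}$$
*is a noetherian heart.*

## 4. Convolution on cohomology

In this section we construct a class that is central among algebraic classes in characteristic zero, and we compute how it acts on Hilbert polynomials.

**Notation 4.1.** Let $E$ be an elliptic curve with $\mathbb Z[\alpha]\subset\mathrm{End}(E)$ over an algebraically closed field of characteristic $0$ or $p$, and let $A=E^g$. We write $H^*$ for $\ell$-adic cohomology with $\ell\ne p$ and Tate twists trivialized. Let $N(A)\subset H^*(A)$ be the $\mathbb Q$-span of the algebraic classes.

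For $\varphi\in M_g(\mathbb Z[\alpha])$ with $\varphi^\dagger=-\varphi$ put
$$\eta=\tfrac12c_1(P_\varphi),\qquad x\star y=\mathrm{add}_*\big((x\boxtimes y)\,e^\eta\big).$$
Additivity of $P_\varphi$ and the projection formula show that $\star$ is associative and that the class $\mathrm{pt}$ of a point is its unit. They also show that, for an isogeny $u$, the bijection $u_*$ carries the product for $u^\dagger\varphi u$ to the product for $\varphi$.

**Lemma 4.2.** *Let $\varphi=\beta-\beta^\dagger$ and $b=\frac12\Delta^*c_1(P_\beta)$, where $\Delta$ is the diagonal. For perfect $F,G\in\mathcal V(\beta)$,*
$$\mathrm{ch}^b(F*G)=\mathrm{ch}^b(F)\star\mathrm{ch}^b(G).$$

*Proof.* By additivity,
$$\mathrm{add}^*b-\mathrm{pr}_1^*b-\mathrm{pr}_2^*b=\tfrac12c_1(P_{\beta+\beta^\dagger})=c_1(P_\beta)-\eta.$$
Todd classes are trivial, so the claim follows from Grothendieck–Riemann–Roch. ∎

**Definition 4.3.** A *frame* for $\varphi$ is an isogeny $u\in M_g(\mathbb Z[\alpha])$ with
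$$u^\dagger\varphi u=\pi\cdot\mathrm{diag}(d_1,\dots,d_g),\qquad d_j>0.$$
A frame exists whenever the hermitian matrix $\varphi/\pi$ is positive definite. Let $E_j\subset E^g$ be the $j$-th axis. A frame determines classes $\rho_u$ and $\omega_u$ by
$$\rho_u=\sum_jd_j^{-1}\,u_*[E_j]\in N(A),\qquad u^*\omega_u=\sum_jd_j\,\mathrm{pr}_j^*(\mathrm{pt}).$$
The class $\omega_u\in\mathrm{NS}(A)_{\mathbb Q}$ is ample. Put
$$\Theta x=\tfrac12(\rho_u\star x+x\star\rho_u),\qquad h_x(z)=\int_Ax\,e^{z\omega_u}.$$

**Proposition 4.4.** *Let $u$ be a frame for $\varphi$.*

1. *In characteristic zero, $\rho_u$ commutes with every element of $(N(A),\star)$.*
2. *For every $x\in H^*(A)$ we have $h_{\Theta x}=gz\,h_x-(z^2+\tfrac p4)\,h_x'$.*

*Proof.* Using $u_*$ we may assume that $u=1$ and that $\varphi$ is diagonal.

First let $g=1$ and $\varphi=d\pi$, so that $\rho=d^{-1}\in H^0(E)$. Exchanging the factors of $E\times E$ preserves $\mathrm{add}$ and sends $\eta$ to $-\eta$. Hence $\mathrm{add}_*\eta=0$. Moreover $\int c_1(P)^2=-2$ and $\deg\pi=p$, so $\int\eta^2/2=-d^2p/4$. This gives
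$$\rho\star1=1\star\rho=-\tfrac{dp}4\,\mathrm{pt},\qquad\rho\star\mathrm{pt}=\mathrm{pt}\star\rho=d^{-1}.\tag{4.1}$$
For $\xi\in H^1(E)$, exchanging the factors gives
$$\rho\star\xi=-\xi\star\rho=U\xi,\qquad U\xi:=\tfrac12\,\mathrm{add}_*\big((1\boxtimes\xi)\,c_1(P_\pi)\big).\tag{4.2}$$
The operator $U$ does not depend on $d$. By associativity and (4.1), it satisfies $U^2=-p/4$.

For general $g$, left multiplication by $\rho_u$ on $H^*(E)^{\otimes g}$ is the sum over $j$ of the operators just computed, acting on the $j$-th factor. The same holds for right multiplication. No signs occur, since $\rho$ and $\mathrm{pt}$ are even.

(1): Any given class is defined over a finitely generated field. So we may work over $\mathbb C$ with singular cohomology. The operator $U$ is an endomorphism of the rational Hodge structure $H^1(E)$. Hence it acts by a purely imaginary number $\varepsilon$ on $H^{1,0}$ and by $-\varepsilon$ on $H^{0,1}$. By (4.1) and (4.2), the commutator with $\rho_u$ acts on $H^{a,b}(A)$ by $2\varepsilon(a-b)$. So it kills algebraic classes.

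(2): For $g=1$ we have $h_1=dz$ and $h_{\mathrm{pt}}=1$, and $h_\xi=0$ for $\xi\in H^1$. The formula follows from (4.1) and (4.2). Since $h$ is multiplicative on external products, the general case follows from the Leibniz rule. ∎

**Corollary 4.5.** *Let $g$ be even, and let $v\in N(A)$ satisfy $\Theta v=\mu v$ with $\mu\in\mathbb Q$. Then $h_v$ is a rational multiple of $(z^2+p/4)^{g/2}$.*

*Proof.* We may assume that $h=h_v\in\mathbb Q[z]$ is non-zero. It satisfies
$$(z^2+\tfrac p4)\,h'=(gz-\mu)\,h.$$
Comparing orders of vanishing shows that every complex root of $h$ is a root of $z^2+p/4$. So $h$ is a multiple of $(z^2+p/4)^e$ for some $e$. Comparing leading coefficients gives $2e=g$. ∎

## 5. Non-trivial Brauer classes

We first show that no positive tensor power of $\mathcal W_p$ is Morita equivalent to the same power of $\mathcal W'_p$ (Theorem 5.5). The results of the introduction are deduced from this.

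### 5.1. Objects of rank one

**Notation 5.1.** Fix $p$ and $n\ge1$, and put $m=4n$. Let $R,\kappa,k$ be as in Notation 3.1. We assume that $R$ dominates the local ring of the place in Notation 2.8. Then $(E_p,\alpha)$ extends over $R$ with special fiber $(E_0,\alpha)$. Over $R$ put
$$\beta=(\alpha+t)^{\oplus n},\qquad\beta'=(\bar\alpha+t)^{\oplus n},\qquad\gamma=\beta\oplus\beta'^\dagger,\qquad A=E_p^{2m},$$
$$\mathcal V=\mathcal V(\gamma)\simeq\mathcal W_p^{\otimes n}\otimes(\mathcal W_p'^{\otimes n})^{\rm rev}.$$

The hermitian matrix $(\pi+s)/\pi$ has eigenvalues $1\pm\sqrt{(p-1)/p}>0$. So we can choose a frame $u$ for $\beta-\beta^\dagger=(\pi+s)^{\oplus n}$. Its entrywise conjugate $\bar u$ is a frame for $\beta'^\dagger-\beta'=(\pi-s)^{\oplus n}$, with the same numbers $d_j$. Thus $u\oplus\bar u$ is a frame for $\gamma-\gamma^\dagger$, and its class is
$$\rho_A=\rho_u\boxtimes\mathrm{pt}+\mathrm{pt}\boxtimes\rho_{\bar u}.$$

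Let $B=E_0^m$ over $\kappa$, and let $\mathcal L$ be a very ample line bundle on $B$. Let $\mathcal T\subset\mathrm{Perf}(B)$ be the heart of Proposition 3.6 for $b=\frac12\Delta^*c_1(P_\beta)$ and $\omega=\omega_u$.

**Construction 5.2.** The ∞-categories $\mathcal V$, $\mathcal V^\vee$ and $\mathrm{End}_R(\mathcal V)$ are the derived ∞-categories of $A$, $A$ and $A\times A$. Consider the two pairings
$$\begin{aligned}\mathcal V\times\mathcal V&\to\mathrm{End}_R(\mathcal V),& I\boxdot J&=I*(-)*J,\\ \mathcal V\times\mathcal V^\vee&\to\mathrm{End}_R(\mathcal V),& I'\boxtimes J'&=J'(-)\otimes I'.\end{aligned}$$
Both preserve perfect complexes and commute with base change.

By Lemma 2.10 (2) and Proposition 2.7 there is a monoidal equivalence
$$\mathcal V_0\simeq\mathrm{End}_\kappa(\mathrm D(B))\simeq\mathrm D(B\times B),\qquad F\boxtimes F'\mapsto F*(-)*\iota_*F'.\tag{5.1}$$
It induces equivalences $\mathcal V_0^\vee\simeq\mathrm D(B\times B)$ and $\mathrm{End}_\kappa(\mathcal V_0)\simeq\mathrm D(B^4)$. Here a kernel $Q$ on $B^4$ acts by $X\mapsto\int_{x_2,x_3}Q(x_1,x_2,x_3,x_4)\otimes X(x_2,x_3)$. In these coordinates
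$$I\boxdot J=I(x_1,x_2)\otimes J(x_3,x_4),\qquad I'\boxtimes J'=I'(x_1,x_4)\otimes J'(x_2,x_3).\tag{5.2}$$

Form $\mathcal T_B$ and $\mathcal T_{B^3}$ as in Theorem 3.7, with $\mathcal T$ on the first factor and with the line bundles $\mathcal L$ and $\mathcal L^{\boxtimes3}$. By (5.2), the Künneth formula and Serre vanishing, both pairings send $\mathcal T_B\times\mathrm{Coh}(B\times B)$ to $\mathcal T_{B^3}$. Theorem 3.2 provides the lifts

- $\mathcal A\subset\mathcal V_k$ of $\mathcal T_B$,
- $\mathcal B\subset\mathcal V_k$ and $\mathcal B'\subset\mathcal V_k^\vee$ of $\mathrm{Coh}(B\times B)$,
- $\mathcal E\subset\mathrm{End}_k(\mathcal V_k)$ of $\mathcal T_{B^3}$.

Choosing models over a common ring $R'$, we see that
$$\mathcal A\boxdot\mathcal B\subset\mathcal E,\qquad\mathcal A\boxtimes\mathcal B'\subset\mathcal E.\tag{5.3}$$

**Proposition 5.3.** *Suppose that $\mathcal V_k$ is Morita trivial. Then there are non-zero objects $I\in\mathcal A$, $J\in\mathcal B$ and objects $I'\in\mathcal A$, $J'\in\mathcal B'$ such that*
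$$I\boxdot J\simeq I'\boxtimes J'.$$

*Proof.* By Lemma 2.2 (2) we have $\mathcal V_k\simeq\mathrm{End}_k(\mathcal C)\simeq\mathcal C\otimes\mathcal C^\vee$ for a dualizable $\mathcal C$. Hence $\mathcal V_k^\vee\simeq\mathcal C^\vee\otimes\mathcal C$. For $x\in\mathcal C$ and $\xi\in\mathcal C^\vee$, the external products under these equivalences are
$$[x,\xi]=\xi(-)\otimes x\in\mathcal V_k,\qquad\langle\xi,x\rangle=\big(X\mapsto\xi(X(x))\big)\in\mathcal V_k^\vee.$$
Composing functors gives an equivalence, natural in all four variables,
$$[x,\xi]\boxdot[y,\zeta]\simeq[x,\zeta]\boxtimes\langle\xi,y\rangle.\tag{5.4}$$

The objects $[x,\xi]$ generate $\mathcal V_k$ under colimits. The objects whose cohomology with respect to $\mathcal A$ vanishes are closed under colimits and do not include the unit. So some $[x,\xi]$ has non-zero cohomology. Cohomology preserves filtered colimits. By Lemma 2.3 (1) there are therefore small morphisms $f$ in $\mathcal C$ and $g$ in $\mathcal C^\vee$ with
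$$I:=\mathrm{Im}_{\mathcal A}[f,g]\ne0.$$
Likewise there are small morphisms $f',g'$ with $J:=\mathrm{Im}_{\mathcal B}[f',g']\ne0$. Put
$$I'=\mathrm{Im}_{\mathcal A}[f,g'],\qquad J'=\mathrm{Im}_{\mathcal B'}\langle g,f'\rangle.$$
By Lemma 2.3 (2), all four morphisms factor through perfect complexes. So $I,J,I',J'$ lie in $\mathcal A,\mathcal B,\mathcal A,\mathcal B'$, respectively. By (5.3), Lemma 3.5 applies to both pairings. Together with (5.4) it gives
$$I\boxdot J\simeq\mathrm{Im}_{\mathcal E}\big([f,g]\boxdot[f',g']\big)\simeq\mathrm{Im}_{\mathcal E}\big([f,g']\boxtimes\langle g,f'\rangle\big)\simeq I'\boxtimes J'.\qquad∎$$

**Proposition 5.4.** *Objects $I,J,I',J'$ as in the conclusion of Proposition 5.3 do not exist.*

*Proof.* Suppose that they exist, and choose models over a common ring $R'$. We view their special fibers $I_0,J_0,I'_0,J'_0$ as complexes on $B\times B$. By Nakayama's lemma, $I_0$ is a non-zero object of $\mathcal T_B$ and $J_0$ is a non-zero coherent sheaf. Let $T$ be the endomorphism of $N(B)$ defined by
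$$T(\mathrm{ch}^b(G))=\mathrm{ch}^b(I_0(G)).$$
It is well defined by Grothendieck–Riemann–Roch.

*The operator $T$ has rank at most one.* Perfect complexes with equivalent generic fibers have special fibers with the same class in $K_0$. This holds because $i^*i_*=0$ on $K_0$. After enlarging $R'$, equation (5.2) therefore gives
$$[I_0(x_1,x_2)\otimes J_0(x_3,x_4)]=[I'_0(x_1,x_4)\otimes J'_0(x_2,x_3)]\quad\text{in }K_0(B^4).$$
For perfect $G$, tensor with $G(x_2)\otimes\mathcal L^r(x_3)\otimes\mathcal L^r(x_4)$ and push forward to the first factor. We obtain
$$\chi\big(J_0\otimes(\mathcal L^r\boxtimes\mathcal L^r)\big)\cdot[I_0(G)]=\chi\big(J_0'\otimes(G\boxtimes\mathcal L^r)\big)\cdot[I'_0(\mathcal L^r)].$$
Fix $r$ so large that the first Euler characteristic is positive. Then the image of $T$ lies in the $\mathbb Q$-span of $\mathrm{ch}^b(I'_0(\mathcal L^r))$.

*The operator $T$ commutes with $\Theta$.* By Lemma 4.2 and Grothendieck–Riemann–Roch, the action (5.1) makes $N(B)$ a module over $(N(A_0),\star)$. Here Chern characters on $A_0$ are twisted by the class $b_\gamma=\frac12\Delta^*c_1(P_\gamma)$. This class restricts to $b$ on the first factor of $A_0=B\times B$ and to $\iota^*b$ on the second. So an algebraic class $a\boxtimes a'$ acts by
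$$x\mapsto a\star x\star\iota_*a'.$$
By (2.1) we have $\iota\bar u=u\iota$, and hence $\iota_*\rho_{\bar u}=\rho_u$. Thus $\rho_A$ acts on $N(B)$ as $2\Theta$, where $\Theta$ is the operator of the frame $u$.

The specialization isomorphism $H^*(A_k)\cong H^*(A_0)$ is compatible with $\star$, with $\rho_A$ and with Chern characters of complexes on $A_{R'}$. So it carries $\mathrm{ch}^{b_\gamma}(I)$ to an element of $N(A_0)$ that acts as $T$. Since $k$ has characteristic zero, $\mathrm{ch}^{b_\gamma}(I)$ commutes with $\rho_A$ by Proposition 4.4 (1). Hence $T$ commutes with $\Theta$.

*The contradiction.* The image of $T$ is stable under $\Theta$ and has dimension at most one over $\mathbb Q$. By Corollary 4.5, for every perfect $G$ the polynomial $h_{I_0(G)}$ is a rational multiple of $(z^2+p/4)^{m/2}$.

For $r\gg0$ the complex $I_0(\mathcal L^r)$ lies in $\mathcal T$, so it vanishes by Proposition 3.6. Any $m+1$ consecutive powers of $\mathcal L$ generate $\mathrm D(B)$ [Or, Theorem 4]. Therefore $I_0=0$, which is a contradiction. ∎

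**Theorem 5.5.** *Let $k_1$ be a field containing $\overline{\mathbb Q}$ and let $n\ge1$. Then $\mathcal W_p^{\otimes n}$ and $\mathcal W_p'^{\otimes n}$ are not Morita equivalent over $k_1$.*

*Proof.* Let $F$ be the number field of Notation 2.8. In Notation 5.1 we may take $\kappa$ of arbitrarily large cardinality, by forming $R$ from the Witt vectors of $\kappa$. So we can arrange that $k_1$ embeds into $k$ over $F$. A Morita equivalence over $k_1$ would give one over $k$. Then $\mathcal V_k$ would be Morita trivial by Proposition 2.7. This contradicts Propositions 5.3 and 5.4. ∎

### 5.2. Linear independence

**Theorem 5.6.** *Let $k$ be an algebraically closed field of characteristic zero, and fix an embedding $\overline{\mathbb Q}\subset k$. The classes $[\mathcal W_p]$, for primes $p\equiv3\pmod4$, are linearly independent over $\mathbb Z$ in $\mathrm{Br}_2(k)$.*

*Proof.* Suppose that $\sum_in_i[\mathcal W_{p_i}]=0$ with distinct primes $p_i$ and $n_1>0$. Extend the automorphism of Lemma 2.10 (3) to $k$. It acts on $\mathrm{Br}_2(k)$ and transforms the relation into
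$$n_1[\mathcal W'_{p_1}]+\sum_{i>1}n_i[\mathcal W_{p_i}]=0.$$
Subtracting gives $n_1[\mathcal W_{p_1}]=n_1[\mathcal W'_{p_1}]$, which contradicts Theorem 5.5. ∎

**Corollary 5.7.**

1. *For every non-zero commutative $\overline{\mathbb Q}$-algebra $S$, the classes $[\mathcal W_p]$ are linearly independent in $\mathrm{Br}_2(S)$.*
2. *For $R$ as in Notation 5.1, the kernel of $\mathrm{Br}_2(R)\to\mathrm{Br}_2(\kappa)$ contains an element of infinite order.*

*Proof.* (1): Map $S$ to an algebraically closed field and apply Theorem 5.6.

(2): The class $[\mathcal W_p]-[\mathcal W'_p]$ lies in the kernel by Lemma 2.10 (2). It has infinite order by Theorem 5.5. ∎

### 5.3. Enriched functors

We end by translating the result into enriched terms. We write $\mathcal P_{\mathcal V}(\mathcal C)$ for enriched presheaves and $\mathrm{EnrFun}_{\mathcal V}$ for left $\mathcal V$-enriched functors, as in [He].

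**Corollary 5.8.** *Let $k$ be algebraically closed of characteristic zero, and let $\mathcal V$ be a non-empty finite tensor product of ∞-categories $\mathcal W_p$ over $k$.*

1. *The functor $\mathcal V\otimes(-)$ is an equivalence from $\mathrm{Pr}_k$ to the ∞-category of $\mathcal V,\mathcal V$-bimodules in $\mathrm{Pr}_k$.*
2. *For no small left $\mathcal V$-enriched ∞-category $\mathcal C$ is the $k$-linear functor*
$$\mathrm D(k)\to\mathrm{EnrFun}_{\mathcal V}(\mathcal C,\mathcal P_{\mathcal V}(\mathcal C))$$
*that sends $k$ to the Yoneda embedding an equivalence.*

*Proof.* (1): By Proposition 2.7 and Lemma 2.2 (1), $\mathcal V$ is an invertible $\mathcal V\otimes\mathcal V^{\rm rev},\mathrm D(k)$-bimodule.

(2): Put $\mathcal M=\mathcal P_{\mathcal V}(\mathcal C)$. By [He, Theorem 1.5], the target is the ∞-category of colimit-preserving $\mathcal V$-linear endofunctors of $\mathcal M$. The $\mathcal V$-module $\mathcal M$ is dualizable [Be, Theorem 1.7]; see [He2] for the comparison of models. Let $\mathcal M^*$ be its dual. The functor in question is the coevaluation $\mathrm D(k)\to\mathcal M^*\otimes_{\mathcal V}\mathcal M$. Suppose that it is an equivalence.

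By (1), the evaluation $\mathcal M\otimes\mathcal M^*\to\mathcal V$ has the form $\mathcal V\otimes\epsilon$ for a morphism $\epsilon:\mathcal N\to\mathrm D(k)$ in $\mathrm{Pr}_k$. By the triangle identity, $\mathcal M\otimes\epsilon$ is an equivalence.

Since $\mathcal M\ne0$, there is a non-zero representable presheaf $x$. It is compact, because evaluation of presheaves preserves colimits and the unit of $\mathcal V$ is compact. Hence for $y,y'\in\mathcal N$ we have
$$\mathrm{RHom}(x\boxtimes y,\,x\boxtimes y')\simeq\mathrm{RHom}\big(y,\,\mathrm{REnd}(x)\otimes y'\big).$$
A splitting of $k\to\mathrm{REnd}(x)$ exhibits $\mathrm{RHom}(y,y')$ as a retract of this complex, naturally in $\mathcal N$. So $\epsilon$ is fully faithful. Its image is a non-zero localizing subcategory of $\mathrm D(k)$, so $\epsilon$ is an equivalence.

Thus the evaluation is an equivalence as well, and $\mathcal M$ is an invertible $\mathcal V,\mathrm D(k)$-bimodule. This contradicts Theorem 5.6. ∎

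## References

[AP] D. Abramovich, A. Polishchuk, *Sheaves of t-structures and valuative criteria for stable complexes*, J. reine angew. Math. 590 (2006).

[AG] B. Antieau, D. Gepner, *Brauer groups and étale cohomology in derived algebraic geometry*, Geom. Topol. 18 (2014).

[AGH] B. Antieau, D. Gepner, J. Heller, *K-theoretic obstructions to bounded t-structures*, Invent. Math. 216 (2019).

[BMT] A. Bayer, E. Macrì, Y. Toda, *Bridgeland stability conditions on threefolds I*, J. Algebraic Geom. 23 (2014).

[BFN] D. Ben-Zvi, J. Francis, D. Nadler, *Integral transforms and Drinfeld centers in derived algebraic geometry*, J. Amer. Math. Soc. 23 (2010).

[Be] J. Berman, *Enriched ∞-categories I: enriched presheaves*, arXiv:2008.11323.

[Br] T. Bridgeland, *Stability conditions on K3 surfaces*, Duke Math. J. 141 (2008).

[ENO] P. Etingof, D. Nikshych, V. Ostrik, *Weakly group-theoretical and solvable fusion categories*, Adv. Math. 226 (2011).

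[FHLT] D. Freed, M. Hopkins, J. Lurie, C. Teleman, *Topological quantum field theories from compact Lie groups*, CRM Proc. Lecture Notes 50 (2010).

[Fu] R. Fushimi, *Bridgeland stability conditions and derived base change*, arXiv:2612.46312.

[GH] D. Gepner, R. Haugseng, *Enriched ∞-categories via non-symmetric ∞-operads*, Adv. Math. 279 (2015).

[Ha] R. Haugseng, *The higher Morita category of $\mathbb E_n$-algebras*, Geom. Topol. 21 (2017).

[He] H. Heine, *On bienriched ∞-categories*, arXiv preprint (2024).

[He2] H. Heine, *An equivalence between enriched ∞-categories and ∞-categories with weak action*, Adv. Math. 417 (2023).

[HOW] S. Hellerman, D. Orlando, M. Watanabe, *Quantum information theory of the gravitational anomaly*, arXiv:2101.03320.

[Hi] V. Hinich, *Yoneda lemma for enriched ∞-categories*, Adv. Math. 367 (2020).

[La] S. Lang, *Elliptic Functions*, 2nd ed., Springer, 1987.

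[Lg] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).

[LMPSZ] C. Li, E. Macrì, A. Perry, P. Stellari, X. Zhao, *Stability conditions on products of curves and Hilbert schemes of surfaces*, arXiv:2512.14207.

[HA] J. Lurie, *Higher Algebra*, 2017.

[SAG] J. Lurie, *Spectral Algebraic Geometry*, 2018.

[MR] V. B. Mehta, A. Ramanathan, *Homogeneous bundles in characteristic p*, Lecture Notes in Math. 997 (1983).

[Mu] S. Mukai, *Fourier functor and its application to the moduli of bundles on an abelian variety*, Adv. Stud. Pure Math. 10 (1987).

[Or] D. Orlov, *Remarks on generators and dimensions of triangulated categories*, Mosc. Math. J. 9 (2009).

[P1] A. Polishchuk, *Symplectic biextensions and a generalization of the Fourier–Mukai transform*, Math. Res. Lett. 3 (1996).

[P2] A. Polishchuk, *Analogue of Weil representation for abelian schemes*, J. reine angew. Math. 543 (2002).

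[P3] A. Polishchuk, *Constant families of t-structures on derived categories of coherent sheaves*, Mosc. Math. J. 7 (2007).

[SS] S. Sanford, N. Snyder, *Invertible fusion categories*, arXiv:2407.02597.

[Si] J. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.

[St] G. Stefanich, *Classification of fully dualizable linear categories*, arXiv:2307.16337.

[Td] Y. Toda, *Stability conditions and Calabi–Yau fibrations*, J. Algebraic Geom. 18 (2009).

[To] B. Toën, *Derived Azumaya algebras and generators for twisted derived categories*, Invent. Math. 189 (2012).

[Vo] C. Voisin, *A counterexample to the Hodge conjecture extended to Kähler varieties*, Int. Math. Res. Not. 2002, no. 20.
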